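\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\GL}{GL}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Moduli of K-stable Fano varieties over the integers]{On the moduli of K-stable Fano varieties over the integers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that K-stable Fano varieties, singular ones included, form a separated moduli scheme over $\Z$. In every characteristic, both K-stability and K-semistability are Zariski open, and a stability threshold in $(0,1]$ is computed by a divisor. In particular, K-stability is equivalent to uniform K-stability. The proofs use neither resolution of singularities nor the minimal model program.
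\end{abstract}

\maketitle

\section{Introduction}

Odaka \cite{Od12} showed that complex K\"ahler--Einstein Fano manifolds with finite automorphism group, that is, the smooth K-stable Fano varieties, have a separated moduli algebraic space. The main step was the Zariski openness of this condition (see also \cite{Don15}). The space is quasi-projective \cite{LWX18}, and it now sits inside the projective K-moduli space of possibly singular Fano varieties \cite{BX19,BLX22,Xu20,CP21,XZ20,LXZ22}.

That theory is built on K\"ahler geometry, or on vanishing theorems, complements and the minimal model program. Xu and Zhuang \cite[\S2]{XZ26} ask whether it extends to positive characteristic and to $\Z$, where these tools are missing. We extend the construction of the moduli space of K-stable varieties, and the main theorems behind it, to that setting.

A \emph{Fano variety} is here a normal projective variety $X$ of dimension $n\ge1$ over an algebraically closed field, with $-K_X$ ample and $\Q$-Cartier. For a prime divisor $F$ over $X$, let $A(F)$ be its log discrepancy, let $A^+=\max(A,0)$, and put
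\[
S(F)=\frac1{(-K_X)^n}\int_0^\infty\operatorname{vol}(-K_X-tF)\,dt,\qquad
\delta(X)=\inf_F\frac{A^+(F)}{S(F)}
\]
as in \cite{FO18,BJ20}. We call $X$ \emph{K-stable} if $A(F)>S(F)$ for all $F$, \emph{K-semistable} if $\delta(X)\ge1$, and \emph{uniformly K-stable} if $\delta(X)>1$. In characteristic zero these are the usual notions \cite{Fuj19,Li17,BX19}. A \emph{Fano family of index $r$} is a flat, finitely presented, projective morphism $\X\to B$ with normal integral geometric fibres, such that $\omega_{\X/B}^{-r}$ extends from the smooth locus to a relatively ample line bundle. We do not require $r$ to be minimal.

\begin{Thm}\label{moduli}
Fix $n$ and $r$. The Fano families of index $r$ with K-stable fibres of dimension $n$ form an algebraic stack, locally of finite type over $\Z$, with finite diagonal. Its coarse moduli space is a separated scheme, and every quasi-compact open subset of this scheme is quasi-projective over $\Z$.
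\end{Thm}

For $r=1$, the part of the complex fibre which parametrizes smooth varieties is Odaka's space. As in \cite{Od12}, the construction rests on an openness theorem. Ours covers K-semistability as well.

\begin{Thm}\label{open}
Let $\X\to B$ be a Fano family over any scheme. The K-stable fibres and the K-semistable fibres are each parametrized by a Zariski open subset of $B$. More generally, $\{\delta\ge c\}$ is open for $0<c\le1$, and $\min(\delta,1)$ is locally constructible on the open set $\{\delta>0\}$.
\end{Thm}

The point of Theorem \ref{open} is that $\delta$ cannot accumulate at $1$ from below, which lower semicontinuity alone would allow. The same argument shows that no uniformity hypothesis is needed in Theorem \ref{moduli}.

\begin{Thm}\label{divisor}
Let $X$ be a Fano variety in any characteristic with $0<\delta(X)\le1$. Then $\delta(X)=A(F)/S(F)$ for some prime divisor $F$ over $X$. In particular, a Fano variety is K-stable if and only if it is uniformly K-stable.
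\end{Thm}

In characteristic zero, Theorem \ref{divisor} is due to Liu, Xu and Zhuang \cite{LXZ22}, and Theorem \ref{open} follows from it and \cite{BL22,BLX22,Xu20}. Our proofs do not use those results.

We replace birational geometry by the Wronskian operations on the anticanonical ring. A filtration which respects them is dominated by a valuation of controlled log discrepancy (Proposition \ref{dominate}). Next we compare a valuation computing $\delta$ with a polydisc around it, over a larger valued field. This shows that the valuation is Abhyankar, and that it is determined in a bounded degree (Proposition \ref{core}). A convexity argument then gives Theorems \ref{open} and \ref{divisor} together.

Several ideas are borrowed. Measuring discrepancies by logarithmic forms is due to Temkin \cite{Tem16}; see Canton \cite{Can20} for a Frobenius version. The maximality argument in Proposition \ref{dominate} is modelled on Berkovich's proof that spectra are nonempty \cite{Ber90}. Minimizers as generic limits, and the uniform estimates they require, come from \cite{BJ20,BL22}. Perturbing the weights of a minimizer comes from \cite{LXZ22}, and the filtrations attached to two limits come from \cite{BX19}. Section \ref{rest} says which parts of the characteristic zero theory are not obtained here.

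\section{Proofs}

Let $X$ be a geometric fibre, over a field $k$, of a Fano family with connected Noetherian base. Put $K=k(X)$ and $\omega=\bigwedge^n\Omega_{K/k}$. Replacing $r$ by a multiple, we assume the following on all fibres: $L=\mathcal O_X(-rK_X)$ is very ample, its positive powers have no higher cohomology, and the ring
\[
R=\bigoplus_{m\ge0}R_m,\qquad R_m=H^0(X,L^m)\subset\omega^{-rm},
\]
is generated by $R_1$. Put $N_m=\dim R_m$. A constant is \emph{uniform} if it depends only on $n$, $r$ and the $N_m$. Elements of $R$ are always taken homogeneous.

We write norms additively. Over a spherically complete field, two norms $\psi,\psi'$ on a finite-dimensional space have a common orthogonal basis $(e_i)$, and the numbers $\psi(e_i)-\psi'(e_i)$ form their \emph{relative spectrum} \cite{BE21}. Its sum is the difference of the induced norms on the determinant. If $\psi-\psi'\ge\lambda$ on a subspace $U$, then at least $\dim U$ members of the spectrum are $\ge\lambda$, and likewise for $\le$. For norms on $R$, or on a scalar extension of $R$, let $E_m(\psi,\psi')$ be the mean of the spectrum in degree $m$, divided by $m$. Let $E(\psi,\psi')$ be its limit.

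A \emph{filtration} $\chi$ is a collection of norms on the $R_m$ over the trivially valued field $k$, with $\chi(1)=0$ and $\chi(st)\ge\chi(s)+\chi(t)$. We write $\inf\chi$ and $\sup\chi$ for the infimum and supremum of $\chi(s)/\deg s$, and call $\chi$ \emph{bounded} if both are finite. In that case $E(\chi)=E(\chi,0)$ exists, and is the mean of the concave transform of $\chi$ on an Okounkov body \cite{BC11}. The filtration $\hat\chi(s)=\lim\chi(s^l)/l$ has the same concave transform, so $E(\hat\chi)=E(\chi)$. The other limits used below reduce to this case by Lemma \ref{reduce}.

Suppose that $\psi,\psi'$ are multiplicative, and that $\varphi=(\psi-\psi')/\deg$ has finite infimum $\lambda_-$ and supremum $\lambda_+$. A subspace $s^lR_j\subset R_M$ with $j/M\to u$ has asymptotic proportion $u^n$, and on it
\begin{equation}\label{sub}
(1-u)\varphi(s)+u\lambda_-\le\varphi\le(1-u)\varphi(s)+u\lambda_+ .
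\end{equation}
Integrating against $d(u^n)$ gives
\begin{equation}\label{mean}
\frac{\lambda_++n\lambda_-}{n+1}\le E(\psi,\psi')\le\frac{n\lambda_++\lambda_-}{n+1}.
\end{equation}
The same argument gives the left inequality for any bounded filtration, with $\psi'=0$.

A \emph{divisorial valuation} is $v=c\ord_F$ with $c\in\Q_{\ge0}$; the trivial valuation is allowed. It defines a bounded filtration with $\inf v=0$ and $E(v)=rS(v)$. For $\eta\in\omega$ put $\chi_v(\eta)=c(\ord_F\eta+1)$, where the order is taken on a model containing $F$, and extend $\chi_v$ multiplicatively to all powers of $\omega$. Then $\chi_v(s)=v(s)-jA(v)$ for $s\in\omega^{-j}$, where $v(s)$ is the value of $v$ on the $\Q$-Cartier divisor of $s$ on $X$.

We first compare $E_m$ with $E$.

\begin{Lem}\label{uniform}
There is a uniform sequence $\eps_m\to0$ such that $E_m(v)\le(1+\eps_m)E(v)$ for all divisorial $v$. In positive characteristic we also have $E_m(v)\ge(1-\eps_m)E(v)-\eps_mA^+(v)$.
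\end{Lem}

\begin{proof}
Put $V_m^\lambda=\{s\in R_m\mid v(s)\ge\lambda\}$ and $g(\lambda)=\lim m^{-n}\dim V_m^{\lambda m}$, which exists for almost all $\lambda$. Then
\[
mN_mE_m(v)=\int_0^\infty\dim V_m^\lambda\,d\lambda,\qquad g(0)E(v)=\int_0^\infty g(\lambda)\,d\lambda .
\]
Choose $x_0,\dots,x_n\in R_1$ such that the $y_i=x_i/x_0$ are local coordinates centred at a smooth point where $x_0\neq0$.

Take a basis $(s_\beta)$ of $V_m^\lambda$ with distinct lexicographic leading exponents $\beta$ in $y$. The sections $s_\beta^lx_0^{nl}y^\alpha$, for $\alpha\in[0,l)^n$, have distinct leading exponents and lie in $V^{l\lambda}_{l(m+n)}$. Hence
\[
\dim V_m^\lambda\le(m+n)^ng\bigl(\lambda/(m+n)\bigr).
\]
Integration gives the first assertion.

In characteristic $p$, let $q=p^e$ and let $\Tr\colon\omega^{1+qj}\to\omega^{1+j}$ be the trace of the $e$-th Frobenius. It preserves regular sections and satisfies $\chi_v(\Tr\eta)\ge\chi_v(\eta)/q$. Thus $v(\Tr\eta)\ge v(\eta)/q-A^+(v)$. Write $dy=dy_1\wedge\dots\wedge dy_n$ and $c=r(n+1)-1$. The section $x_0^{n+1}dy$ is regular, so for $\alpha\in[0,q)^n$ we have semilinear maps
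\[
R_{qm}\to R_{m+c},\qquad s\mapsto(x_0^{n+1}dy)^{r-1}\Tr\bigl(s\,x_0^{q(n+1)}y^\alpha dy\bigr).
\]
They are jointly injective, because the $y^\alpha$ are a basis of $K$ over $K^q$. Therefore $\dim V_{qm}^{q(\lambda+A^+(v))}\le q^n\dim V_{m+c}^\lambda$. Letting $q\to\infty$ gives
\[
m^ng\bigl((\lambda+A^+(v))/m\bigr)\le\dim V^\lambda_{m+c},
\]
and we integrate again.
\end{proof}

We now introduce the Wronskians. For $y\in(K^*)^n$ write $\dlog y=dy/(y_1\cdots y_n)$. If $\dlog y\ne0$, then $y$ is a separating transcendence basis. In that case put $\theta_i=y_i\,\partial/\partial y_i$ and $\theta^{(\alpha)}=y^\alpha\partial^{(\alpha)}$, where $\partial^{(\alpha)}$ is the Hasse derivative.

Let $\rho=\binom{n+d}{n}$ and $D=\binom{n+d}{n+1}=d\rho/(n+1)$. On the smooth locus, the bundle of $d$-jets of $L^j$ has rank $\rho$ and determinant $L^{j\rho}\otimes\omega_X^D$. The determinant of the jets of $s_1,\dots,s_\rho\in R_j$ is
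\begin{equation}\label{wronski}
W_d(s_1,\dots,s_\rho)=x^\rho\det\bigl(\theta^{(\alpha)}(s_i/x)\bigr)_{i,\,|\alpha|\le d}\,(\dlog y)^D,
\end{equation}
for any separating $y$ and any nonzero $x\in\omega^{-rj}$. Taking $x=x_0^d$ and $y_i=x_i/x_0$, we find for $x_0,\dots,x_n\in R_j$ that
\begin{equation}\label{power}
W_d\bigl((x^\alpha)_{|\alpha|=d}\bigr)=\pm W_1(x_0,\dots,x_n)^D,\qquad W_1(x_0,\dots,x_n)=x_0\cdots x_n\dlog y .
\end{equation}
Both sides vanish if $\dlog y=0$.

We call $W_d$ on $R_j$ an \emph{operation} if $2\le d\le j$ and $r\mid D$. By normality, its values lie in $R_{j\rho-D/r}$, and this degree is larger than $j$. Operations are multilinear. They are defined in any Fano family and commute with base change, since sections extend from the relative smooth locus.

\begin{Def}
A filtration $\chi$ is \emph{admissible} if $\chi(W_d(s_1,\dots,s_\rho))\ge\sum\chi(s_i)$ for all operations. The same definition applies to supermultiplicative norms over a valued field.

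A \emph{logarithmic valuation} is a real valuation $w$ of $K/k$, extended multiplicatively to the lines $\omega^j$, such that $w(\dlog y)\ge0$ for all $y\in(K^*)^n$.
\end{Def}

If $z$ are \'etale coordinates at the generic point of $F=\{z_1=0\}$, then $\chi_v(\dlog z)=0$, and the corresponding $\theta^{(\alpha)}$ do not lower $v$. So $\chi_v$ is admissible by \eqref{wronski}. Subtracting $c\deg$ with $c\ge0$ preserves admissibility. A multiplicative admissible filtration is a logarithmic valuation, by \eqref{power}.

\begin{Prop}\label{dominate}
Let $\chi$ be a bounded admissible filtration. Let $g\in R$ be nonzero, of positive degree, and vanish on the singular locus of $X$. Then there is a logarithmic valuation $w$ with $w\ge\hat\chi$ on $R$ and $w(g)=\hat\chi(g)$.
\end{Prop}

\begin{proof}
For $x=(x_0,\dots,x_n)$ in $R_j$, put $J(x)=W_1(x)^r\in R$. Given $\eps>0$, Fekete's lemma gives a constant $C$ such that $\chi(x_i^l)\ge l(\hat\chi(x_i)-\eps)-C$ for all $i$ and $l$. By \eqref{power} and admissibility,
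\[
\chi\bigl(J(x)^{D/r}\bigr)\ge D\sum_i(\hat\chi(x_i)-\eps)-(n+1)\rho C .
\]
Let $d\to\infty$ through multiples of $r(n+1)!$, so that $\rho/D\to0$. We find that $\psi=\hat\chi$ satisfies
\begin{equation}\label{first}
\psi(J(x))\ge r\sum_i\psi(x_i)\quad\text{for all }x .
\end{equation}

Consider the filtrations $\psi\ge\hat\chi$ which satisfy \eqref{first} and $\psi(s^l)=l\psi(s)$, now allowing the value $+\infty$ on nonzero elements. If $\psi(f)<\infty$, the increasing limit
\[
\psi_f(s)=\lim_l\bigl(\psi(f^ls)-l\psi(f)\bigr)
\]
is again such a filtration, because $J(fx)=f^{r(n+1)}J(x)$. It satisfies $\psi_f\ge\psi$ and $\psi_f(fs)=\psi(f)+\psi_f(s)$.

Restrict to those $\psi$ with $\psi(gs)=\hat\chi(g)+\psi(s)$ for all $s$. This class contains $\hat\chi_g$. It is closed under $\psi\mapsto\psi_f$ and under suprema of chains. By Zorn's lemma it has a maximal element $w$. Then $w_f=w$ whenever $w(f)<\infty$, so $w$ is multiplicative.

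The homogeneous prime ideal $\{w=\infty\}$ does not contain $g$, so it defines a subvariety $Z$ which meets the smooth locus. Suppose that $Z\ne X$. At a general point of $Z$ there are local coordinates $x_i/x_0$ such that $x_0$ does not vanish there and $x_1$ vanishes on $Z$. Then $J(x)$ does not vanish on $Z$, contrary to \eqref{first}. Hence $w$ is finite on nonzero elements. It therefore extends to the lines $\omega^j$, and \eqref{first} says that it is logarithmic.
\end{proof}

The next two lemmas lead from logarithmic valuations back to divisors.

\begin{Lem}\label{hasse}
Let $w$ be a logarithmic valuation, and suppose that $w(\dlog y)\le\eps$. Then $w(\theta^{(\alpha)}f)\ge w(f)-c|\alpha|\eps$ for all $f\in K$ and all $\alpha$. Here $c=1$ in characteristic zero, and $c=np$ in characteristic $p$.
\end{Lem}

\begin{proof}
Replacing $y_i$ by $f$ multiplies $\dlog y$ by $\theta_if/f$. So $\theta_i$ lowers $w$ by at most $\eps$. In characteristic zero we conclude from $\theta^{(\alpha)}=\prod\binom{\theta_i}{\alpha_i}$.

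In characteristic $p$, the projections of $K=\bigoplus_{\beta\in[0,p)^n}K^py^\beta$ are the operators $\prod_i(1-(\theta_i-\beta_i)^{p-1})$. They lower $w$ by at most $n(p-1)\eps$. By iteration, the projections onto the summands $K^qy^\beta$ lower $w$ by at most $n(q-1)\eps$, for $q=p^e$. Given $\alpha\ne0$, choose $q$ with $|\alpha|<q\le p|\alpha|$. Then $\theta^{(\alpha)}$ acts on $K^qy^\beta$ by the scalar $\binom\beta\alpha$.
\end{proof}

For separating $y$ we have the Taylor homomorphism
\[
\tau\colon K\to K[[\xi_1,\dots,\xi_n]],\qquad\tau(f)=\sum_\alpha\theta^{(\alpha)}(f)\,\xi^\alpha,
\]
with $\tau(y_i)=y_i(1+\xi_i)$. For a valuation $u$ and $t>0$, the Gauss valuation $G_{u,t}(\sum c_\alpha\xi^\alpha)=\min(u(c_\alpha)+t|\alpha|)$ is defined on the \emph{convergent} series, namely those with $u(c_\alpha)+t|\alpha|\to\infty$.

\begin{Lem}\label{approx}
Let $w$ be a logarithmic valuation. For all $m$ and $\eps>0$ there is a divisorial $v$ with $w\le\chi_v+\eps$ on $R_m$.
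\end{Lem}

\begin{proof}
First, divisorial valuations are dense among the valuations of $K/k$, for pointwise convergence. Indeed, let $u$ be a nontrivial valuation and let $f_i\in K^*$ be finitely many functions. Choose $f_0$ with $u(f_0)>0$, a large integer $l$, and integers $l_i$ with $l_iu(f_0)\le lu(f_i)\le(l_i+1)u(f_0)$. The elements $f_0$, $f_i^l/f_0^{l_i}$ and $f_0^{l_i+1}/f_i^l$ lie in a normal finitely generated subalgebra of the valuation ring, with fraction field $K$. In this algebra $f_0$ is not a unit. A height one prime containing $f_0$ gives, after scaling, the required approximation.

Adding a nonnegative multiple of $\deg$ to $w$, we may assume that $\inf_yw(\dlog y)=0$. Fix a small rational $t>0$. By Lemma \ref{hasse}, there is a separating $y$ with
\begin{equation}\label{half}
w(\dlog y)\le t,\qquad w(\theta^{(\alpha)}f)\ge w(f)-t|\alpha|/2\quad\text{for all }f,\alpha .
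\end{equation}
So for $u=w$ and any $f\in K^*$, the series $\tau f$ converges and $G_{u,t}(\tau f-f)>u(f)$. We claim that, for a given $f$, this remains true for all $u$ near $w$.

Choose a polynomial $P(Y,Z)$ over $k$ with $P(y,f)=0$ and $c=P_Z(y,f)\ne0$. Let $\tilde f$ be a truncation of $\tau f$, and write $P(\tau y,\tilde f+Z)=\sum c_iZ^i$ with $c_i\in K[\xi]$. Choose first a large real $\sigma$, and then a long truncation. Then the following hold for $u=w$ and $G=G_{u,t}$:
\begin{gather*}
\sigma>u(f),\qquad G(\tilde f-f)>u(f),\qquad G(c_0)>u(c)+\sigma,\\
G(c_1-c)>u(c),\qquad G(c_i)+(i-1)\sigma>u(c)\quad(i\ge2).
\end{gather*}
These are finitely many strict inequalities, so they hold for $u$ near $w$. For such $u$, the map $Z\mapsto Z-c^{-1}\sum c_iZ^i$ is a contraction on the set of convergent series with $Z(0)=0$ and $G(Z)\ge\sigma$, over the completion of $(K,u)$. Its fixed point is the unique formal root without constant term, which is $\tau f-\tilde f$. This proves the claim.

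Let $(s_j)$ be a $w$-orthogonal basis of $R_m$, and put $f_j=s_j(\dlog y)^{rm}\in K$. Then $w(f_j)\ge w(s_j)$. Choose a divisorial $u$ so near $w$ that $u(f_j)\ge w(f_j)-t$, and that the claim holds for the $f_j$ and for a set of generators of the field $K$. Then $v=G_{u,t}\circ\tau$ defines a valuation of $K$, and $v(f_j)=u(f_j)$.

On $k(y)$, the valuation $v$ is a restriction of the divisorial valuation $G_{u,t}$ of $K(\xi)$. Divisorial valuations are preserved by restriction to subfields and by finite extensions, so $v$ is divisorial. Under $\tau$, the operator $\theta_i$ becomes $(1+\xi_i)\partial/\partial\xi_i$, so it lowers $v$ by at most $t$. Choose $z$ with $\chi_v(\dlog z)=0$. From $\dlog z=\det(\theta_iz_l/z_l)\dlog y$ we get $\chi_v(\dlog y)\le nt$. Hence $\chi_v(s_j)\ge w(s_j)-t-rmnt$.
\end{proof}

\begin{Cor}\label{ding}
Suppose that $\delta=\delta(X)>0$. Let $\chi$ be a bounded admissible filtration or a logarithmic valuation.
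\begin{enumerate}
\item[(i)] $\chi$ is bounded. If $\inf\chi\ge-b$, then $E(\chi)\le\bigl(\frac1{\min(\delta,1)}-1\bigr)b$.
\item[(ii)] If $\delta\ge\delta_0>1$, there are $\gamma>0$ and $m_0$, uniform once $\delta_0$ is fixed, such that
\[
E_m(\chi)+\frac\gamma m\max_{R_m\setminus0}\chi\le0\qquad(m\ge m_0).
\]
In particular $E(\chi)+\gamma\sup\chi\le0$.
\end{enumerate}
\end{Cor}

\begin{proof}
Since $R_1$ generates $R$, we have $\inf\chi>-\infty$. By Proposition \ref{dominate} and Lemma \ref{approx}, for all $m$ and $\eps$ there is a divisorial $v$ with $\chi\le\chi_v+\eps$ on $R_m$. Some $s\in R_m$ has $v(s)=0$, so $0\le rA(v)\le b+\eps$. Lemma \ref{uniform} and \eqref{mean} give
\[
E_m(\chi)\le\Bigl(\frac{1+\eps_m}{\delta}-1\Bigr)rA(v)+\eps,\qquad
\frac1m\max_{R_m\setminus0}\chi\le\frac{n+1}\delta\,rA(v)+\eps .
\]
Both assertions follow.
\end{proof}

We will apply this corollary to norms through the following construction.

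\begin{Lem}\label{reduce}
Consider a Fano family over the valuation ring of a spherically complete field with algebraically closed residue field. Let $\psi_0$ be the norm on the ring of the generic fibre whose unit balls are the integral sections. Let $\psi$ be an admissible norm with $|\psi-\psi_0|\le C\deg$. Then the closed fibre has a bounded admissible filtration whose spectrum in each degree is the relative spectrum of $(\psi,\psi_0)$.
\end{Lem}

\begin{proof}
Let $\chi(\bar s)$ be the largest value of $\psi$ on integral lifts of $\bar s$. A basis which is orthonormal for $\psi_0$ and orthogonal for $\psi$ shows that this maximum exists and that $\chi$ has the stated spectrum. Products and Wronskians commute with reduction, so $\chi$ is admissible.
\end{proof}

\begin{Lem}\label{special}
\begin{enumerate}
\item[(i)] $\delta$ is invariant under extension of the algebraically closed ground field. If $B$ is of finite type over $\Z$ and $\delta\ge c$ at all closed points, then $\delta\ge c$ at all points.
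\item[(ii)] If $\eta\in B$ specializes to $b\in B$, then $\delta_\eta\ge\min(\delta_b,1)$. If moreover $\delta_b>1$, then $\delta_\eta>1$.
\end{enumerate}
\end{Lem}

\begin{proof}
(i) Extension of the ground field preserves $A(F)$ and $S(F)$. Conversely, a divisor $F$ and a model containing it are defined over a finitely generated algebra, over the smaller field or over $\Z$. On a dense open subset of its spectrum, $F$ remains geometrically prime with the same log discrepancy. There the dimensions of all the spaces $V_m^\lambda$ can only go up, by semicontinuity. So $A^+/S$ does not increase when we specialize to a closed point of this subset.

(ii) We may assume that $\delta_b>0$. Choose a valuation ring of $\overline{k(\eta)}$ with centre $b$, and let $v$ be divisorial on the fibre over $\overline{k(\eta)}$. Intersect the flags defining $\chi_v$ with the integral sections, and reduce. This gives an admissible filtration on the closed fibre with the same spectrum.

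Corollary \ref{ding}(i) now gives $A(v)\ge\min(\delta_b,1)S(v)$. By \eqref{mean}, $\sup v\ge(1+1/n)rS(v)$. So if $\delta_b>1$, Corollary \ref{ding}(ii) gives $(1+\gamma)A(v)\ge(1+\gamma+\gamma/n)S(v)$.
\end{proof}

We take generic limits by means of ultraproducts. Suppose that $B$ is affine. Let $X_i$ be geometric fibres over fields $k_i$, indexed by a set with an ultrafilter. The ultraproduct $k_\infty$ of the $k_i$ gives a geometric fibre $X_\infty$. Each $R_m(X_\infty)$ is the ultraproduct of the $R_m(X_i)$, compatibly with products and Wronskians. ``For most $i$'' means on a member of the ultrafilter.

If $0<\delta(X)\le1$, a \emph{minimizer} is a bounded, multiplicative, admissible filtration $w$ with $\inf w=-1$ and $E(w)=1/\delta(X)-1$.

\begin{Lem}\label{limit}
\begin{enumerate}
\item[(i)] Suppose that the $X_i$ have positive characteristic. Then $\lim\delta(X_i)\ge\min(\delta(X_\infty),1)$. If $\delta(X_\infty)>1$, then $\lim\delta(X_i)>1$.
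\item[(ii)] If $X$ has positive characteristic and $0<\delta(X)\le1$, then $X$ has a minimizer after an extension of $k$.
\end{enumerate}
\end{Lem}

\begin{proof}
Let $v_i$ be divisorial on $X_i$, with $E(v_i)=1$ and $\lim rA^+(v_i)\le c<\infty$. By \eqref{mean}, $\sup v_i\le n+1$. So $w=\lim v_i-c\deg$ is a bounded, multiplicative, admissible filtration on $X_\infty$, with $\inf w=-c$. Lemma \ref{uniform} gives $E(w)\ge1-c$.

For (i), we may assume that $\delta(X_\infty)>0$, and we can take any $c>\lim\delta(X_i)$. Corollary \ref{ding}(i) gives $c\ge\min(\delta(X_\infty),1)$. If $\delta(X_\infty)>1$, then Corollary \ref{ding}(ii) and \eqref{mean} give $(1+\gamma)c\ge1+\gamma+\gamma/n$.

For (ii), take $X_i=X$ for $i\in\mathbb N$, with a nonprincipal ultrafilter, and choose $v_i$ with $rA(v_i)\to c=\delta(X)$. Then $w/c$ is a minimizer, by Corollary \ref{ding}(i).
\end{proof}

Let $s=(s_j)$ be a finite list of elements of $R$ of positive degree which contains a basis of $R_1$. Let $a=(a_j)$ be real weights. An \emph{expression} is a formula built from the symbols $s_j$ by products and operations. Its \emph{weight} is the sum of the $a_j$ over all occurrences of the symbols. There are finitely many expressions of each degree $M$. Put
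\[
\Phi_M(s,a)=\frac1{MN_M}\max\{\text{total weight of a basis of $R_M$ made of expressions}\},
\]
and $\Phi=\limsup\Phi_M$. These functions are nondecreasing and \emph{convex} in $a$. We have $\Phi_M(s,a)=E_M(\chi)$, where $\chi$ is the smallest admissible filtration with $\chi(s_j)\ge a_j$ for all $j$. Indeed, $\{\chi\ge\lambda\}$ is spanned by the expressions of weight at least $\lambda$.

The following proposition takes the place of boundedness of complements and of finite generation.

\begin{Prop}\label{core}
Given $\delta_0>0$, there is a uniform $m$ with the following property. Let $\delta_0\le\delta(X)\le1$, and let $w$ be a minimizer.
\begin{enumerate}
\item[(a)] There are ratios $y_1,\dots,y_n$ of elements of $R_m$ such that $w(\sum c_\beta y^\beta)=\min\{w(y^\beta)\mid c_\beta\ne0\}$ for all nonzero polynomials over $k$.
\item[(b)] If $s$ lists $w$-orthogonal bases of $R_1$ and $R_m$, and $a_j=w(s_j)$, then $\Phi(s,a)=E(w)$.
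\end{enumerate}
\end{Prop}

\begin{proof}
Write $\delta=\delta(X)$. We have $\inf_yw(\dlog y)=0$. Otherwise $w+c\deg$ would be logarithmic for some small $c>0$, contrary to Corollary \ref{ding}(i). Fix $t>0$, and choose $y$ as in \eqref{half}. The integer $m$ will not depend on $t$.

\smallskip
\emph{Step 1: a polydisc around $w$.}
Let $H$ be a spherically complete, algebraically closed extension of the valued field $(K,w)$, with value group $\R$ and residue field $\kappa$. For a filtration $\chi$, let $\chi_H$ be the tensor product norm on $R_H=R\otimes_kH$. If $\chi$ is multiplicative, so is $\chi_H$, since a tensor product of domains over $k$ is a domain.

Extend $\tau$ to an $H$-algebra map $K\otimes_kH\to H[[\xi]]$. It sends $y_i\otimes y_i^{-1}-1$ to $\xi_i$, and we give this element the same name. The map is injective, because its source is a domain algebraic over $H[\xi]$. For $f\in K\otimes H$ and $0\ne x\in\omega^j$, put
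\[
w_t(fx)=G_{w,t}(\tau f)+w(x).
\]
By \eqref{half}, this is a well-defined valuation which extends $w$, and $w_t\ge w_H$ on $R_H$.

The difference $w_t-0_H$ is linearly bounded. To see the upper bound, fix $0\neq x\in R_1$ and a basis of $K$ over $k(y)$. Let $s\in R_j\otimes H$ with $0_H(s)=0$. Multiplication by $s/x^j$ has a matrix $h^{-j}Q$, where $h\in k[y]$ is fixed and the entries of $Q$ lie in $\mathcal O_H[y]$ and have degree $O(j)$. The reduction of $\det Q$ is nonzero, because $K\otimes\kappa$ is a domain. The affine substitution from $y$ to $\xi$ changes Gauss valuations of these polynomials by $O(j)$. So Cramer's rule gives $w_t(x^j/s)\ge-O(j)$.

The operators $\xi^\alpha\partial_\xi^{(\alpha)}$ do not lower $w_t$, and
\begin{equation}\label{dxi}
w_t(\dlog\xi)=w(\dlog y)-nt\in[-nt,0].
\end{equation}
So \eqref{wronski}, in the coordinates $\xi$, shows that $w_t-rnt\deg$ is admissible. This norm is at least $0_H-(1+rnt)\deg$. Apply Lemma \ref{reduce} to the constant family, and Corollary \ref{ding}(i) to $X_\kappa$. We get
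\[
E(w_t,0_H)-rnt\le(1/\delta-1)(1+rnt).
\]
Since $E(w_H,0_H)=1/\delta-1$, this says that $E(w_t,w_H)\le rnt/\delta$. By \eqref{mean},
\begin{equation}\label{key}
0\le w_t-w_H\le Ct\deg,\qquad C=rn(n+1)/\delta_0 .
\end{equation}

\smallskip
\emph{Step 2: counting exponents.}
For $0\ne s\in R_j\otimes H$, let $\nu(s)\in\mathbb N^n$ be the lexicographically smallest exponent at which the minimum defining $w_t(s)$ is attained. Then $\nu$ is additive on products. By \eqref{half}, $w_t(s)\ge w_H(s)+t|\nu(s)|/2$. So \eqref{key} gives $|\nu(s)|\le2Cj$.

The set $\Gamma_j$ of values of $\nu$ in degree $j$ has $N_j$ elements, because the reduction of the unit ball of $w_t$ is an $N_j$-dimensional space of polynomials over $\kappa$. The semigroup of the pairs $(j,\nu(s))$ generates $\Z^{n+1}$, since $\nu(x)=0$ and each $\xi_i$ is a ratio of sections. By \cite[Proposition 2.1]{LM09}, its Okounkov body $\Delta\subset[0,2C]^n$ has volume $\lim N_j/j^n$.

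For a convex subset of $[0,2Cm]^n$, the volume and the number of lattice points differ by $O(m^{n-1})$, uniformly. So $\Gamma_m$ omits only $O(m^{n-1})$ lattice points of $m\Delta$. Put $\eps=(n+2)^{-n}/3$. For a uniform $m$, the following then hold:
\begin{itemize}
\item $\Gamma_m$ contains $\beta,\beta+e_1,\dots,\beta+e_n$ for some $\beta$, where the $e_i$ are the unit vectors;
\item the convex hull of $\Gamma_m$ has volume at least $(1-\eps)\operatorname{vol}(m\Delta)$.
\end{itemize}
By the same proposition of \cite{LM09}, the $l$-fold sum $\Gamma_m+\dots+\Gamma_m$ has at least $(1-2\eps)N_{lm}$ elements for large $l$.

\smallskip
\emph{Step 3: proof of} (a).
Let $\lambda\ge0$ be the minimum of $w(\dlog y')$ over the finitely many tuples $y'=(s_{j_1}/s_{j_0},\dots,s_{j_n}/s_{j_0})$ formed from a $w$-orthogonal basis of $R_m$. Choose $x_0,\dots,x_n\in R_m\otimes H$ with $\nu(x_0)=\beta$ and $\nu(x_i)=\beta+e_i$. The logarithmic Jacobian of the $x_i/x_0$ with respect to $\xi$ has leading term $1$. So multilinearity, \eqref{dxi} and \eqref{key} give
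\[
\sum w_H(x_i)+\lambda\le w_t\bigl(W_1(x_0,\dots,x_n)\bigr)\le\sum w_t(x_i)\le\sum w_H(x_i)+(n+1)Cmt .
\]
As $t$ is arbitrary, $\lambda=0$.

Take $y'$ which attains the minimum. By Lemma \ref{hasse}, its operators $\theta^{(\alpha)}$ do not lower $w$. Each monomial term of a polynomial $f$ in $y'$ is a linear combination of the $\theta^{(\alpha)}f$, since the matrix $\binom\beta\alpha$ is unitriangular. So each term has value at least $w(f)$. This proves (a).

\smallskip
\emph{Step 4: a logarithmic valuation $w'$ with $w'\ge w$ on $R_m$ equals $w$.}
We have $\inf w'\ge-1$. By Corollary \ref{ding}(i), $w'$ is bounded and $E(w',w)\le0$.

Choose one element of $R_m\otimes H$ for each value in $\Gamma_m$. For each point of the $l$-fold sum of $\Gamma_m$, choose a product of $l$ of these elements with that value of $\nu$. These products are $w_t$-orthogonal. By \eqref{key}, each of them satisfies $w'_H\ge w_t-Ctlm$. So on their span,
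\[
w'_H\ge w_t-Ctlm\ge w_H-Ctlm .
\]
Thus, for large $l$, at most a proportion $2\eps$ of the relative spectrum of $(w',w)$ in degree $lm$ lies below $-Ctlm$.

Let $\lambda_-$ and $\lambda_+$ be the infimum and supremum of $(w'-w)/\deg$. Apply the upper bound of \eqref{sub} with $u=1/(n+2)$, for which $u^n>2\eps$. It gives $(1-u)\lambda_-+u\lambda_+\ge-Ct$. Letting $t\to0$, we get
\[
(n+1)\lambda_-+\lambda_+\ge0 .
\]
On the other hand, \eqref{mean} and $E(w',w)\le0$ give $n\lambda_-+\lambda_+\le0$. Hence $\lambda_-\ge0$, and then $\lambda_+\le0$. So $w'=w$.

\smallskip
\emph{Step 5: proof of} (b).
Let $\chi$ be the smallest admissible filtration with $\chi(s_j)\ge a_j$. Then $\chi\le w$, so $\chi$ is bounded. Fix $g$ as in Proposition \ref{dominate}. Apply that proposition to each nonzero multiple of $g$. By Step 4, the valuation it produces is always $w$. So $\hat\chi=w$ on $gR$, which has codimension $o(N_M)$ in degree $M$. Therefore $\Phi(s,a)=E(\chi)=E(\hat\chi)=E(w)$.
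\end{proof}

Recall that a valuation of $K/k$, of any rank, is \emph{Abhyankar} if its rational rank and the transcendence degree of its residue field add up to $n$. We use the following theorem, which holds in all characteristics.

\begin{Thm}[{\cite[Theorem 1.1]{KK05}}]\label{KK}
Let $v$ be an Abhyankar valuation of $K/k$ of rational rank $e$, with $k$ algebraically closed. Let finitely many nonzero elements of its valuation ring be given. Then $v$ is centred at a smooth point of some model of $K$, whose local ring has dimension $e$ and has regular parameters $z_1,\dots,z_e$ in which each given element is a monomial times a unit.
\end{Thm}

\begin{proof}[Proof of Theorems \ref{open} and \ref{divisor}]
Locally on the base, a Fano family descends to a ring of finite type over $\Z$. So by Lemma \ref{special}(i) we may assume that $B$ is affine and of finite type over $\Z$. Suppose first that $B$ is integral, with generic point $\eta$. We prove two statements.
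\begin{enumerate}
\item[(1)] If $\delta_\eta>1$, then $\delta\ge\delta_0$ on a dense open subset, for some $\delta_0>1$.
\item[(2)] If $0<\delta_\eta\le1$, then $\delta=\delta_\eta$ on a dense open subset, and $\delta_\eta$ is computed by a divisor.
\end{enumerate}

Consider the ultrafilters on the set of closed points of $B$ which contain every dense open subset. For each of them, $X_\infty$ lies over $\eta$. If (1) failed, then by Lemma \ref{special}(i) one of these ultrafilters would have $\lim\delta(X_i)\le1$. This contradicts Lemma \ref{limit}(i).

For (2), fix any such ultrafilter, and write $\delta_i=\delta(X_i)$. By Lemma \ref{special}, the first assertion will follow if we show that $\delta_i=\delta_\eta$ for most $i$. Lemmas \ref{special}(ii) and \ref{limit}(i) give $\delta_\eta/2\le\delta_i\le\delta_\eta$ for most $i$. After extending $k_i$, choose a minimizer $w_i$ on $X_i$. Proposition \ref{core} applies to all of them with the same $m$. Let $(s^i,a^i)$ be the data in part (b) of that proposition. The lists $s^i$ define a list $s$ on $X_\infty$.

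The pairs $(X_i,s^i)$ are points of a Noetherian affine scheme, namely a bundle of frames over $B$. The prime ideal of $(X_\infty,s)$ is finitely generated, so it vanishes at $(X_i,s^i)$ for most $i$. For these $i$, any expressions which form a basis on $X_i$ also form a basis on $X_\infty$. Hence
\begin{equation}\label{transfer}
\Phi(s,a^i)\ge\Phi(s^i,a^i)=1/\delta_i-1 .
\end{equation}

The $w_i$ define a valuation $v_\infty$ of $k_\infty(X_\infty)$, with values in the ultrapower of $\R$. It is Abhyankar by Proposition \ref{core}(a). It is nontrivial, because each $w_i$ is nontrivial on $k_i(X_i)$, and so is nonconstant on $R_1$. Apply Theorem \ref{KK} to elements whose values span the value group over $\Q$. We obtain a local ring $\mathcal O$ with parameters $z_1,\dots,z_e$, $e\ge1$, whose values are linearly independent over $\Q$. Complete them by units to \'etale coordinates $z=(z_1,\dots,z_n)$. For $b\in\Q_{>0}^e$, the monomial valuation $v_b$ with weights $b$ is divisorial, and $\chi_{v_b}(\dlog z)=0$.

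Put $f_j=s_j(\dlog z)^{r\deg s_j}$, and write it as a quotient of two elements of $\mathcal O$. Any nonzero element of $\mathcal O$ is a finite sum of distinct monomials in $z_1,\dots,z_e$ with unit coefficients; one takes the minimal monomials of its power series expansion. Exactly one of these monomials has the least value under $v_\infty$. Let $\beta_j\in\Z^e$ be the difference of these leading exponents for the numerator and the denominator of $f_j$.

Let $\sigma\subset\R^e_{>0}$ be the open convex cone given by the finitely many strict inequalities which say that the same monomials are leading, and that the distinct $\beta_j$ are ordered as they are by $v_\infty$. Put
\[
a_j(b)=\langle b,\beta_j\rangle,\qquad\ell(b)=-\min\{a_j(b)\mid\deg s_j=1\}.
\]
These functions are linear on $\sigma$. For rational $b\in\sigma$, we have $\chi_{v_b}(s_j)=a_j(b)$ and $rA(v_b)=\ell(b)$. Therefore
\begin{equation}\label{chain}
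\Phi(s,a(b))\le r\bigl(S(v_b)-A(v_b)\bigr)\le(1/\delta_\eta-1)\,\ell(b).
\end{equation}
The left side is convex in $b$. So it is finite and continuous on $\sigma$, and the inequality between the outer terms holds for all $b\in\sigma$.

Only finitely many identities and inequalities were used, so they hold on $X_i$ for most $i$. For these $i$, the point $b_i=(w_i(z_1),\dots,w_i(z_e))$ lies in $\sigma$, and $w_i(f_j)=a_j(b_i)$. Since $w_i(\dlog z)\ge0$, we get $a^i\le a(b_i)$. In particular $\ell(b_i)\le1$. Together with \eqref{transfer}, this gives
\[
1/\delta_i-1\le\Phi(s,a(b_i))\le(1/\delta_\eta-1)\,\ell(b_i)\le1/\delta_\eta-1\le1/\delta_i-1 .
\]
So equality holds throughout, and $\delta_i=\delta_\eta$.

Moreover, the convex function $\Phi(s,a(b))-(1/\delta_\eta-1)\ell(b)$ is nonpositive on the open cone $\sigma$ and vanishes at $b_i$. It is therefore identically zero. By \eqref{chain}, $v_b$ computes $\delta(X_\infty)$ for every rational $b\in\sigma$. Specializing as in Lemma \ref{special}(i), we get such a divisor over $\overline{k(\eta)}$. This proves (2).

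Every Fano variety is a base change of a geometric generic fibre as above, so (2) gives the first assertion of Theorem \ref{divisor}. A K-stable variety has $\delta\ge1$, and that assertion excludes $\delta=1$. This gives the second assertion.

Now let $B$ be arbitrary, of finite type over $\Z$. The sets $\{\delta>1\}$ and $\{\delta\ge c\}$, for $0<c\le1$, are stable under generization by Lemma \ref{special}(ii). By (1) and (2), each of them contains a dense open subset of the closure of any of its points. Hence they are open. Constructibility follows from (1) and (2) by Noetherian induction.
\end{proof}

We now deduce Theorem \ref{moduli}. We also use Theorem \ref{limits} below, whose proof needs only Corollary \ref{ding} and Lemma \ref{reduce} besides Theorem \ref{divisor}.

\begin{proof}[Proof of Theorem \ref{moduli}]
Normal polarized varieties $(X,L)$ form an algebraic stack, locally of finite type over $\Z$, with affine diagonal. In a family, a homomorphism $L\to\omega^{-r}_{\X/B}$ on the smooth locus is the same as a homomorphism $L\otimes(\bigwedge^n\Omega_{\X/B})^{\otimes r}\to\mathcal O_\X$. These are represented by an affine scheme of finite type over the base \cite[7.7.8]{EGA3}. On a fibre, such a homomorphism is an isomorphism on the smooth locus exactly when it is nonzero and $(L+rK_X)\cdot L^{n-1}=0$. The last condition depends only on the Hilbert polynomial. So Fano families of index $r$ form an algebraic stack, locally of finite type, with affine diagonal.

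By Theorem \ref{open}, the K-stable ones form an open substack. Its diagonal is proper by Theorem \ref{limits}, and hence finite. The Keel--Mori theorem \cite{KM97} gives a separated coarse algebraic space.

It remains to show that a quasi-compact open substack $\mathcal U$ has a quasi-projective coarse space $U$. We may assume that $\mathcal U$ is connected. By statement (1) above and Noetherian induction, $\delta\ge\delta_0>1$ on $\mathcal U$. Replace $L$ by a sufficiently high power. Then the inequality of Corollary \ref{ding}(ii) holds in degree one for all $\chi_v$. By Proposition \ref{dominate} and Lemma \ref{approx}, it holds in degree one for all bounded admissible filtrations.

Let $N=N_1$, let $s$ be a basis of $R_1$, and let $a\in\R^N$ have mean $\bar a$. It follows that if $\bar a+\gamma\max a>0$, then the filtration generated by $(s,a)$ is unbounded. That is, there are nonzero expressions whose weight is an arbitrarily large multiple of their degree.

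Write $\mathcal U=[P/\GL_N]$, where $P$ is the space of bases of $R_1$. The expressions of degree $M$ give a surjection onto $R_M$ from a finite direct sum of tensor powers of the standard representation. This defines an equivariant map from $P$ to a Grassmannian over $\Z$. For rational $\eps>0$, linearize the Grassmannian by $\eps/(MN_M)$ times the Pl\"ucker bundle, twisted by $\det^{-1/N}$. By the Hilbert--Mumford criterion, the image of $P$ consists of stable points if
\begin{equation}\label{HM}
\eps\,\Phi_M(s,a)>\bar a
\end{equation}
for all geometric points $(X,s)$ of $P$ and all $a$ with $\max|a_j|=1$.

Let $\Sigma$ be the compact set of those $a$ which also satisfy $\bar a+\frac\gamma2\max a\ge0$. On the closure of its complement we have $\bar a<0$. So we can fix $\eps$ such that $\bar a<-\eps$ outside $\Sigma$. Monomials show that $\Phi_M\ge-1$, which gives \eqref{HM} outside $\Sigma$.

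On $\Sigma$ we have $\max a>0$, and so $\bar a+\gamma\max a>0$. Fix $C$ with $2^{-n-2}(C+1)>1+1/\eps$. The condition that a given expression be nonzero and have weight greater than $C$ times its degree is open in $|P|\times\Sigma$. These open sets cover, and by quasi-compactness finitely many of them suffice.

Take $M=2M'$, where $M'$ is large and divisible by the degrees of these finitely many expressions. Given a point of $|P|\times\Sigma$, raise its expression to degree $M'$. Multiply it by a monomial basis of $R_{M'}$, and complete the result to a basis of $R_M$ by monomials. This gives
\[
\Phi_M(s,a)\ge-1+(C+1)\frac{N_{M'}}{2N_M}>\frac1\eps,
\]
so \eqref{HM} holds on $\Sigma$ too.

By Seshadri \cite{Ses77}, the semistable locus has a quotient $Q$ which is projective over $\Z$ and separates the stable orbits in each geometric fibre. We obtain a morphism $U\to Q$. The point of the Grassmannian determines the equations of degree $M$ of $X\subset\mathbb P^{N-1}$. So for large $M$, this morphism is injective on geometric points. It is thus quasi-finite and separated, and hence quasi-affine by Zariski's main theorem. Therefore $U$ is a quasi-projective scheme over $\Z$.
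\end{proof}

\section{Revisiting the K-moduli problem}\label{rest}

Theorem \ref{open}, with the first paragraph of the last proof, constructs the stack which a K-moduli theory over $\Z$ has to start from.

\begin{Cor}
The Fano families of index $r$ with K-semistable fibres of dimension $n$ form an algebraic stack, locally of finite type over $\Z$.
\end{Cor}

This falls short of the full K-moduli theorem of characteristic zero, as stated in \cite[\S2]{XZ26}. We do not prove boundedness, so the stacks are only shown to be locally of finite type. We do not construct a moduli space for the strictly semistable points, and the ample line bundle found above is not the CM line bundle. The quotient singularities in \cite{Od12} come from a vanishing theorem, and we make no such claim in positive characteristic.

Proposition \ref{core} shows that a minimizer is asymptotically generated in bounded degree, by products and Wronskians together. It does not show that the associated graded ring is finitely generated. So the divisor in Theorem \ref{divisor} is not shown to come from a test configuration, and this is why we define K-stability by divisors.

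\section{About the limits}

We make no assertion about the existence of K-semistable limits. For varieties of general type, the analogous statement about flat limits fails in positive characteristic \cite{Kol22,Pos25}. Uniqueness does hold. So does the minimization of the CM degree among Fano models, which was proposed in \cite[\S4]{Od12}. In characteristic zero both are due to Blum and Xu \cite{BX19}.

\begin{Thm}\label{limits}
Let $\X$ and $\X'$ be Fano families over a discrete valuation ring, with an isomorphism of their generic fibres. Let $X_0$ and $X_0'$ be their geometric closed fibres.
\begin{enumerate}
\item[(i)] If $X_0$ is K-stable and $X'_0$ is K-semistable, then the isomorphism extends to $\X\cong\X'$.
\item[(ii)] Suppose that $\X$ and $\X'$ come from Fano families over a smooth projective curve $T$ which are isomorphic away from one point. If $X_0$ is K-semistable, then
\[
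-(-K_{\X/T})^{n+1}\le-(-K_{\X'/T})^{n+1}.
\]
\end{enumerate}
\end{Thm}

\begin{proof}
Take a common, sufficiently divisible index $r$. The two families give two lattices in each $R_m$ of the generic fibre. To compare them, we may extend the ring so that it is complete with algebraically closed residue field. The lattices define admissible norms $\psi$ and $\psi'$. Their difference is linearly bounded, since both algebras are generated in degree one.

Lemma \ref{reduce} gives bounded admissible filtrations $\chi$ on $X_0$ and $\chi'$ on $X_0'$. Their spectra are opposite, and $E(\chi)=E(\psi',\psi)$. If $X_0$ is K-semistable, then $E(\chi)\le0$ by Corollary \ref{ding}(i). In the situation of (ii), the degree of the direct image of $L'^m$ minus that of $L^m$ is $mN_mE_m(\chi)$. So (ii) follows from asymptotic Riemann--Roch.

In (i) we also have $E(\chi')\le0$, so $E(\chi)=E(\chi')=0$. By Theorem \ref{divisor}, $\delta(X_0)>1$. So Corollary \ref{ding}(ii) gives $\chi\le0$, that is, $\chi'\ge0$. The left inequality of \eqref{mean} then forces $\chi'=0$. Hence the lattices agree in all degrees, and taking $\operatorname{Proj}$ gives the isomorphism.
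\end{proof}

\end{document}
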